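\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}

\title[A sharp Bishop inequality for entropic curvature]{A sharp Bishop inequality for graphs of nonnegative entropic Ricci curvature}
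\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider graphs whose Ricci curvature in the sense of Erbar-Maas and Mielke is nonnegative. If the degrees are at most $D$, we show that a ball of radius $r$ has at most $Cr^{\lfloor D/2\rfloor}$ vertices. The exponent is optimal. It follows that there are no expanders of nonnegative entropic curvature. We also show that a group with such a Cayley graph is virtually abelian. The proofs rest on an averaged Li-Yau inequality whose dimension comes from the cubic term in the discrete chain rule for the logarithm.
\end{abstract}

\maketitle

\section{Introduction}

A lower bound on the Ricci curvature is the standard hypothesis under which one controls the large-scale geometry of a manifold. On graphs there are three widely used substitutes: the coarse curvature of Ollivier, the condition of Bakry and \'Emery, and the entropic curvature of Erbar-Maas \cite{ErMa12} and Mielke \cite{Mie13}. The last one is the discrete counterpart of the Lott-Sturm-Villani condition. A basic test for each notion is whether nonnegative curvature and bounded degree force polynomial volume growth. For the first two, this has recently been confirmed. Here we settle the problem for the entropic curvature and find the optimal exponent.

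\medskip

We begin with the Riemannian model. On a complete $n$-dimensional manifold of nonnegative Ricci curvature, Bishop's inequality states that
\begin{align}\label{eq:bishop}
\operatorname{vol}B(x,r)\le C_n r^n .
\end{align}
On the same manifold, positive solutions of the heat equation obey the inequality $|\nabla\log u|^2-\partial_t\log u\le n/(2t)$ of Li and Yau \cite{LiYa86}. Applying it to the heat kernel and averaging over the pole, one finds
\begin{align}\label{eq:LY-classical}
\int|\nabla_x\log p_t(x,z)|^2\,p_t(x,z)\,dz\le\frac n{2t}.
\end{align}
We prove discrete forms of \eqref{eq:bishop} and \eqref{eq:LY-classical}. Our curvature condition contains no dimension, so the number $n$ has to be extracted from the degree.

\medskip

Throughout, $G=(V,E)$ is a connected undirected graph, finite or infinite, with graph distance $d$ and closed balls $B(x,r)$. It carries symmetric edge weights $w_{xy}$ and a vertex measure $\mu$. We fix $D\ge2$ and $M\ge1$ and assume
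\begin{align}\tag{B}\label{eq:B}
\deg(x)\le D,\qquad M^{-1}\le w_{xy}\le M,\qquad M^{-1}\le\mu(x)\le M .
\end{align}
With $q(x,y)=w_{xy}/\mu(x)$ and $\nabla_{xy}f=f(y)-f(x)$, the Laplacian is
\[
\Delta f(x)=\sum_{y\sim x}q(x,y)\nabla_{xy}f .
\]
This covers the combinatorial and the normalized Laplacian of an unweighted graph. We write $P_t=e^{t\Delta}$ and $p_t(x,z)=P_t1_{\{z\}}(x)$.

Let $\theta(a,b)=\int_0^1a^{1-\tau}b^\tau\,d\tau$ be the logarithmic mean. For $\rho\ge0$ put
\[
\A(\rho,f)=\sum_{xy\in E}w_{xy}\,\theta\big(\rho(x),\rho(y)\big)(\nabla_{xy}f)^2,
\]
each edge being counted once. We say that $G$ has \emph{nonnegative entropic curvature} if
\begin{align}\tag{E}\label{eq:E}
\A(\rho,P_tf)\le\A(P_t\rho,f)
\end{align}
for all $t\ge0$, all summable $\rho\ge0$ and all bounded $f$. On finite graphs, \eqref{eq:E} is equivalent to the original definition in \cite{ErMa12}, the geodesic convexity of the entropy, see \cite[Theorem 3.1]{ErFa18}. On infinite graphs we take \eqref{eq:E} as the definition.

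From now on
\[
n=\lfloor D/2\rfloor .
\]
The letters $C,c,\gamma$ denote positive constants that depend only on $D$ and $M$ and may change from line to line. Our main result is the following.

\begin{theorem}\label{theo:volume}
Assume \eqref{eq:B} and \eqref{eq:E}. Then
\[
|B(x,r)|\le C\,r^{n}\qquad(x\in V,\ r\ge1).
\]
\end{theorem}

\begin{corollary}\label{cor:gap}
Let $G$ be finite and satisfy \eqref{eq:B} and \eqref{eq:E}. Then the smallest positive eigenvalue of $-\Delta$ satisfies $\lambda_1\le C|V|^{-2/n}$. In particular, no family of expanders of bounded degree has nonnegative entropic curvature.
\end{corollary}

\begin{corollary}\label{cor:groups}
If a finitely generated group has an unweighted Cayley graph of degree $D$ that satisfies \eqref{eq:E}, then it contains $\Z^k$ with finite index for some $k\le n$.
\end{corollary}

\begin{remark}
The lattice $\Z^n$ and the tori $(\Z/L\Z)^n$ show that $n$ cannot be lowered in any of these statements, see Example~\ref{exa:abelian}. Theorem~\ref{theo:volume} also shows that the hexagonal tiling violates \eqref{eq:E} for every choice of weights as in \eqref{eq:B}. We do not prove volume doubling, and the constant $C$ is not explicit.
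\end{remark}

To state the discrete form of \eqref{eq:LY-classical}, let $\KL(\nu|\nu')=\sum\nu\log(\nu/\nu')$ and define
\[
H_t(x)=\sum_zp_t(x,z)\log\frac1{p_t(x,z)},\qquad
I_t(x)=\sum_{y\sim x}q(x,y)\KL\big(p_t(y,\cdot)\,|\,p_t(x,\cdot)\big).
\]
The function $I_t$ takes the place of the left-hand side of \eqref{eq:LY-classical}.

\begin{theorem}\label{theo:LY}
Assume \eqref{eq:B} and \eqref{eq:E}. Then, for $x\in V$, $t\ge1$ and $s\ge\sqrt t$,
\begin{align}\label{eq:LY}
P_sI_t(x)\le\varphi(t):=\frac n{2t}+\frac C{t^{1+\gamma}},
\end{align}
and consequently
\begin{align}\label{eq:entropy}
H_t(x)\le\frac n2\log t+C .
\end{align}
\end{theorem}

Our starting point is an idea of Dier, Kassmann and Zacher \cite{DKZ17}. They keep the exact remainder in the discrete chain rule, so that $|\nabla\log u|^2$ is replaced by a sum of values of
\[
\Upsilon(z)=e^z-1-z .
\]
They also allow for bounds $\varphi(t)$ other than $c/t$. They work under a local curvature-dimension condition and do not treat the entropic curvature or volume growth. The link to our problem is that the partial derivatives of $\theta$ are $\Upsilon(\pm z)/z^2$, where $z=\log(b/a)$. This lets us compare $\A$ with the remainders of \cite{DKZ17}, with good constants.

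It is essential that $\Upsilon$ is not quadratic. Its cubic term forces the increments of a Lipschitz, almost harmonic map to have small third moments at most vertices. Now $D$ vectors with vanishing third moments span at most $D/2$ dimensions, and this is the origin of $n$.

\medskip

We now turn to earlier work. The questions of volume growth and of expanders with nonnegative curvature are Problems L and T in Ollivier's list \cite{Oll10}. Salez \cite{Sal22} excluded such expanders for the Ollivier and the Bakry-\'Emery curvature. For the Ollivier curvature, polynomial growth is proved in \cite{BHM26} for transitive graphs and in \cite{PG26a}, \cite{PG26b} in general. The analogue of Corollary~\ref{cor:groups} is due to \cite{BrBr26} and \cite{BHM26}. For the Bakry-\'Emery condition, volume doubling is proved in \cite{Mue19} under a dimension bound, and in \cite{BPS26} (edge-regular graphs) and \cite{GHH26} without one.

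The work closest to ours is that of Ding, Liu and Zhou \cite{DLZ26}. Under the Bakry-\'Emery condition, they prove a logarithmic Harnack inequality and obtain sharp polynomial growth and a Li-Yau estimate. We use an inequality of the same kind in Section~\ref{sec:harnack}.

These results do not cover \eqref{eq:E}. The two other conditions can be checked on balls of bounded radius, whereas \eqref{eq:E} is a global condition, and the entropic curvature is not comparable to either of them \cite{KLMP24}. Erbar and Fathi \cite{ErFa18} derived from \eqref{eq:E} a Buser inequality and \emph{lower} bounds for $\lambda_1$. We know of no earlier growth bound under \eqref{eq:E}. To our knowledge, even the absence of expanders was open.

Some further ingredients have well-known predecessors. Relative entropies of neighboring heat kernels and the map $x\mapsto\sqrt{p_t(x,\cdot)}$ are familiar from random walks on groups and stationary graphs \cite{ErKa10}, \cite{BDKY15}, \cite{Oza18}. The heat equation for the entropy as a function of the base point appears in \cite{Bam20}. Lemma~\ref{lem:design} is a form of the classical lower bound for the size of a $3$-design \cite{DGS77}.

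\medskip

The plan of the paper is the following. Section~\ref{sec:id} collects the identities we need. Section~\ref{sec:harnack} gives polynomial growth with a crude exponent. In Section~\ref{sec:kernel} we estimate the logarithmic derivatives of the heat kernel beyond the second moment. Section~\ref{sec:maps} treats almost harmonic maps. The two theorems are proved in Section~\ref{sec:LY} and the corollaries in Section~\ref{sec:cor}.

\section{Basic identities}\label{sec:id}

We write $\la f,g\ra=\sum_x\mu(x)f(x)g(x)$, so that $P_t$ is symmetric. Further,
\[
\Gamma(f,g)(x)=\frac12\sum_{y\sim x}q(x,y)\nabla_{xy}f\,\nabla_{xy}g,\qquad\Gamma(f)=\Gamma(f,f).
\]
Put $\lambda=DM^2$. Then $Q=1+\Delta/\lambda$ is a stochastic matrix. If $N$ is a Poisson variable of mean $\lambda t$, we have
\begin{align}\label{eq:poisson}
p_t=\mathbb E\,Q^N,\qquad\partial_tp_t=\mathbb E\big[(N/t-\lambda)Q^N\big].
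\end{align}

Let $\Phi$ be smooth and convex on $(0,\infty)$ and let $u>0$. The chain rule of \cite[Lemma 2.1]{DKZ17} reads
\begin{align}\label{eq:chain}
\begin{split}
\Delta\Phi(u)&=\Phi'(u)\Delta u+R_\Phi[u],\\
R_\Phi[u](x)&=\sum_{y\sim x}q(x,y)\big(\Phi(u(y))-\Phi(u(x))-\Phi'(u(x))\nabla_{xy}u\big)\ge0 .
\end{split}
\end{align}
If $f$ lies between two positive constants, it follows that
\begin{align}\label{eq:interpol}
\frac d{ds}P_s\Phi(P_{t-s}f)=P_sR_\Phi[P_{t-s}f].
\end{align}

\begin{example}
For $\Phi(u)=u^p$ with $p>1$ we write $R_p$ for the remainder. We have $R_2=2\Gamma$, and in this case \eqref{eq:interpol} holds for all bounded $f$. For $\Phi=-\log$ the remainder is $\Psi_\Upsilon(\log u)$, where
\[
\Psi_\Upsilon(v)(x)=\sum_{y\sim x}q(x,y)\Upsilon(\nabla_{xy}v).
\]
For $\Phi(u)=u\log u$ it is the following expression, which is homogeneous of degree one:
\[
R_1[u](x)=\sum_{y\sim x}q(x,y)\,u(y)\,\Upsilon(-\nabla_{xy}\log u).
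\]
\end{example}

\begin{lemma}\label{lem:duhamel}
For $t>0$ and $z\in V$,
\begin{align}\label{eq:duhamel}
p_t(\cdot,z)\log\frac1{p_t(\cdot,z)}=\int_0^tP_{t-s}R_1[p_s(\cdot,z)]\,ds .
\end{align}
Moreover, for $T\ge1$,
\begin{align}\label{eq:HI}
H_T\le C+\int_1^TP_{T-t}I_t\,dt .
\end{align}
\end{lemma}

\begin{proof}
The left-hand side of \eqref{eq:duhamel} is bounded and tends to $0$ as $t\to0$. By \eqref{eq:chain}, applying $\partial_t-\Delta$ to it gives $R_1[p_t(\cdot,z)]\ge0$. So \eqref{eq:duhamel} is Duhamel's formula. Since $\sum_zR_1[p_s(\cdot,z)]=I_s$, summation over $z$ gives $H_t=\int_0^tP_{t-s}I_s\,ds$. Hence $H_T=P_{T-1}H_1+\int_1^TP_{T-t}I_t\,dt$.

There are at most $D^j$ vertices $z$ with $d(x,z)=j$, and for these $p_1(x,z)\le\lambda^j/j!$ by \eqref{eq:poisson}. Thus $H_1(x)\le2\sum_z\sqrt{p_1(x,z)}\le C$.
\end{proof}

We now connect the remainders with the logarithmic mean. Put
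\[
\omega(z)=\frac{\Upsilon(z)}{z^2}=\frac12+\frac z6+O(z^2).
\]
Differentiating $\theta(a,b)=(b-a)/(\log b-\log a)$ gives
\begin{align}\label{eq:dtheta}
\partial_1\theta(a,b)=\omega\big(\log\tfrac ba\big),\qquad\partial_2\theta(a,b)=\omega\big(\log\tfrac ab\big).
\end{align}
The function $\theta$ is concave and homogeneous of degree one, so it lies below its tangent planes, as noted in \cite{ErMa12}. This means
\begin{align}\label{eq:tangent}
\theta(a,b)\le a\,\omega(z)+b\,\omega(-z)\qquad(a,b\ge0,\ z\in\R).
\end{align}

\begin{lemma}\label{lem:compare}
Let $\rho\ge0$ be summable, $v$ bounded, and $u$ positive and bounded.
\begin{itemize}
\item[(i)] $\A(\rho,v)\le\la\rho,\Gamma(v)\ra$ and $\A(\rho,v)\le\la\rho,\Psi_\Upsilon(v)\ra$.
\item[(ii)] $\A(\rho,u^{3/4})\le\frac56\la\rho,R_{3/2}[u]\ra$ and $\Gamma(u^{3/4})\le2R_{3/2}[u]$.
\item[(iii)] If $\rho>0$, then $\la\rho,\Gamma(v)\ra\le\A(\rho,v)+C\A(R_1[\rho],v)$.
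\end{itemize}
\end{lemma}

\begin{proof}
(i) Use \eqref{eq:tangent} on each edge, with $z=0$ and with $z=\nabla_{xy}v$.

(ii) Fix an edge $xy$ and put $a=\sqrt{u(x)}$, $b=\sqrt{u(y)}$. The corresponding bracket in $R_{3/2}[u](x)$ is $\frac12(b-a)^2(2b+a)=\alpha Z$, where
\[
Z=\tfrac32(a+b)(b-a)^2,\qquad\alpha=\frac{2b+a}{3(a+b)}\in[\tfrac13,\tfrac23].
\]
The bracket in $R_{3/2}[u](y)$ is $(1-\alpha)Z$. The Cauchy-Schwarz inequality for $\int_a^b\sqrt\tau\,d\tau$ gives $Z\ge\frac43(\nabla_{xy}u^{3/4})^2$. This proves the second claim.

Since $\omega(-1)=1/e$ and $\omega(1)=e-2\le2/e$, inequality \eqref{eq:tangent} with $z=\pm1$ shows that
\[
\theta\big(\rho(x),\rho(y)\big)\le\tfrac3e\big(\alpha\rho(x)+(1-\alpha)\rho(y)\big)
\]
for $\alpha=\frac13$ and $\alpha=\frac23$, and hence for all $\alpha$ in between. The first claim follows because $\frac9{4e}<\frac56$.

(iii) For $a,b>0$ we have
\[
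\tfrac{a+b}2-\theta(a,b)\le\tfrac12(\sqrt a-\sqrt b)^2\le\tfrac12\,b\,\Upsilon\big(\log\tfrac ab\big),
\]
and the same holds with $a$ and $b$ exchanged. For $a=\rho(x)$ and $b=\rho(y)$, the left-hand side is therefore at most $C\min\{R_1[\rho](x),R_1[\rho](y)\}$. Finally, $\theta$ dominates the minimum.
\end{proof}

\section{A logarithmic Harnack inequality and polynomial growth}\label{sec:harnack}

We first recall why the model spaces satisfy our hypothesis.

\begin{example}\label{exa:abelian}
Let $G$ be an unweighted Cayley graph of an abelian group. For a generator $g$, the operator $\nabla_gf=f(\cdot+g)-f$ commutes with $P_t$. Jensen's inequality gives
\[
(\nabla_gP_tf)^2\le P_t(\nabla_gf)^2,\qquad P_t\theta\big(\rho,\rho(\cdot+g)\big)\le\theta\big(P_t\rho,P_t\rho(\cdot+g)\big).
\]
Together with the symmetry of $P_t$, this implies \eqref{eq:E}.
\end{example}

For the rest of the paper we assume \eqref{eq:E}. The next lemma is the reverse Poincar\'e inequality of \cite{ErFa18}.

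\begin{lemma}
For $t>0$, bounded $f$, summable $\rho\ge0$ and $x\sim y$,
\begin{align}
2t\A(\rho,P_tf)&\le\la\rho,P_tf^2\ra,\label{eq:reverse}\\
(\nabla_{xy}P_tf)^2&\le\frac Ct\big(P_tf^2(x)+P_tf^2(y)\big).\label{eq:edge}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:interpol}, $\la\rho,P_tf^2\ra\ge2\int_0^t\la P_s\rho,\Gamma(P_{t-s}f)\ra\,ds$. The integrand is at least $\A(\rho,P_tf)$ by Lemma~\ref{lem:compare}(i) and \eqref{eq:E}. For \eqref{eq:edge}, take $\rho=1_{\{x,y\}}$.
\end{proof}

The following proof uses the interpolation of R\"ockner and Wang \cite{RoWa10}.

\begin{proposition}\label{prop:harnack}
For $x,y\in V$ and $t>0$,
\[
\KL\big(p_t(y,\cdot)\,|\,p_t(x,\cdot)\big)\le\frac{C\,d(x,y)^2}t .
\]
\end{proposition}

\begin{proof}
Let $j=d(x,y)\ge1$. We move a unit mass from $x$ to $y$ along a shortest path, using time $t/j$ for each edge. At the fraction $\tau$ of this time, the two endpoints of the edge carry the masses $1-m$ and $m=\sin^2(\pi\tau/2)$. Let $\rho_s$, $0\le s\le t$, be the resulting densities with respect to $\mu$. Since $\dot m=\frac{\pi j}t\sqrt{m(1-m)}$ and $m(1-m)\le\theta(1-m,m)$, every function $g$ satisfies
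\[
\la\dot\rho_s,g\ra\le\frac{Cj}t\A(\rho_s,g)^{1/2}.
\]
Let $f$ lie between two positive constants and put $v_s=\log P_{t-s}f$. By \eqref{eq:interpol}, \eqref{eq:E} and Lemma~\ref{lem:compare}(i),
\[
\frac d{ds}\la\rho_s,P_sv_s\ra\le\frac{Cj}t\A(P_s\rho_s,v_s)^{1/2}-\la P_s\rho_s,\Psi_\Upsilon(v_s)\ra\le\frac{C^2j^2}{4t^2}.
\]
Hence $P_t\log f(y)-\log P_tf(x)\le Cj^2/t$. The supremum of the left-hand side over $f$ is the relative entropy in question.
\end{proof}

\begin{corollary}\label{cor:crude}
For $x\in V$, $t>0$ and $r\ge1$,
\begin{align}
I_t(x)&\le C/t,\label{eq:Icrude}\\
\log|B(x,r)|&\le H_{r^2}(x)+C,\label{eq:BH}\\
|B(x,r)|&\le Cr^C.\label{eq:poly}
\end{align}
\end{corollary}

\begin{proof}
The first bound is immediate. For $B=B(x,r)$ define
\begin{align}\label{eq:nu}
\nu_B=\frac1{\mu(B)}\sum_{y\in B}\mu(y)p_t(y,\cdot).
\end{align}
By reversibility, $\nu_B\le M^2/|B|$. Since the relative entropy is convex,
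\[
\log\frac{|B|}{M^2}-H_t(x)\le\KL\big(p_t(x,\cdot)\,|\,\nu_B\big)\le\frac{Cr^2}t .
\]
This gives \eqref{eq:BH}. Combining it with \eqref{eq:HI} and \eqref{eq:Icrude} yields \eqref{eq:poly}.
\end{proof}

By \eqref{eq:poly} and the pigeonhole principle, for every $x$ and every integer $R\ge1$ there is an integer $r$ with
\begin{align}\label{eq:folner}
0\le r<R,\qquad\mu\big(B(x,r+1)\big)\le(1+CR^{-1/2})\,\mu\big(B(x,r)\big).
\end{align}

\section{Logarithmic derivatives of the heat kernel}\label{sec:kernel}

To find the sharp constant in \eqref{eq:Icrude}, we want to replace the relative entropy by a quadratic expression. This requires that the ratio of neighboring heat kernels be close to $1$ outside a set of probability much smaller than $1/t$. The estimates of Section~\ref{sec:harnack} do not give this directly.

Fix $x\in V$ and $t>0$. We write $\bE$ and $\bP$ for integration against $p_t(x,\cdot)$, and we put
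\[
h_t=\frac{p_t(x,\cdot)}\mu=\frac{p_t(\cdot,x)}{\mu(x)},\qquad
r_y=\frac{p_t(y,\cdot)}{p_t(x,\cdot)},\qquad
\ell=\partial_t\log p_t(x,\cdot).
\]
The heat equation in each of the two variables gives
\begin{align}\label{eq:ell}
\ell=\frac{\Delta h_t}{h_t}=\sum_{y\sim x}q(x,y)(r_y-1).
\end{align}
We also need the Fisher information $J_t(x)=\sum_{yz\in E}w_{yz}\nabla_{yz}h_t\,\nabla_{yz}\log h_t$. Since $b-a=\theta(a,b)(\log b-\log a)$, the Cauchy-Schwarz inequality yields
\begin{align}\label{eq:L1grad}
\sum_{yz\in E}|\nabla_{yz}h_t|\le CJ_t(x)^{1/2}.
\end{align}

\subsection{The time derivative}

\begin{lemma}\label{lem:time}
For $t\ge2$ and $a\ge0$,
\begin{itemize}
\item[(i)] $\bE\ell^4\le Ct^{-2}$ and $\bE\ell^2\le Ct^{-10/9}$,
\item[(ii)] $\bP\big(p_t(x,\cdot)\le e^{-a}\big)\le Ct^Ce^{-a/2}$,
\item[(iii)] $J_t(x)\le Ct^{-1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:poisson} and Jensen's inequality, $\bE\ell^4\le\mathbb E(N/t-\lambda)^4\le Ct^{-2}$ for all $t\ge1$. Let $|f|\le1$. Then $|\Delta P_{t/2}f|\le Ct^{-1/2}$. By \eqref{eq:edge}, the functions $P_tf$ and $\Delta P_tf=P_{t/2}\Delta P_{t/2}f$ have Lipschitz constants at most $Ct^{-1/2}$ and $C/t$.

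We average $\Delta P_tf$ over a ball $B(x,r)$ as in \eqref{eq:folner}. Only the edges leaving the ball contribute, so
\[
|\Delta P_tf(x)|\le Ct^{-1/2}R^{-1/2}+CR/t .
\]
Taking $R=\lceil t^{1/3}\rceil$ and the supremum over $f$ gives $\bE|\ell|\le Ct^{-2/3}$. Now use $\bE\ell^2\le(\bE|\ell|)^{2/3}(\bE\ell^4)^{1/3}$.

(ii) By \eqref{eq:poly} there is $m=m(D,M)$ with $\sum_z(1+d(x,z))^{-m}\le C$. Hence
\[
\sum_z\sqrt{p_t(x,z)}\le C\big(\mathbb E(1+N)^m\big)^{1/2}\le Ct^C,
\]
which implies the claim.

(iii) By (ii), $\bE(\log h_t)^2\le C(\log t)^2$. Summation by parts gives $J_t(x)=-\bE[\ell\log h_t]$; the sums converge absolutely because $\sum_{y\sim z}h_t(y)\le C(1+|\ell(z)|)h_t(z)$. By (i), we get $J_t(x)\le Ct^{-5/9}\log t\le Ct^{-1/2}$.
\end{proof}

\subsection{A Poincar\'e inequality with the sharp leading constant}

The usual semigroup proof of the local Poincar\'e inequality needs the arithmetic mean in \eqref{eq:E}. The error caused by the logarithmic mean can be integrated exactly by means of \eqref{eq:duhamel}.

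\begin{lemma}\label{lem:poincare}
For $s\ge2$ and $|g|\le2$,
\[
P_sg^2(x)-\big(P_sg(x)\big)^2\le2s\A(h_s,g)+C\sqrt s\,\la h_s,\Gamma(g)\ra+Ce^{-\sqrt s/3}.
\]
\end{lemma}

\begin{proof}
The left-hand side equals $2\int_0^s\la h_\tau,\Gamma(P_{s-\tau}g)\ra\,d\tau$. By \eqref{eq:duhamel} and Lemma~\ref{lem:time}(ii), the function $R_1[h_\tau]$ is summable for almost every $\tau$. For such $\tau$, Lemma~\ref{lem:compare}(iii), \eqref{eq:E} and Lemma~\ref{lem:compare}(i) give
\[
\la h_\tau,\Gamma(P_{s-\tau}g)\ra\le\A(h_s,g)+C\la P_{s-\tau}R_1[h_\tau],\Gamma(g)\ra .
\]
By \eqref{eq:duhamel}, the last term integrates to $C\la h_sL,\Gamma(g)\ra$, where $L=-\log p_s(\cdot,x)$. The set $\{L>\sqrt s\}$ contributes at most $Ce^{-\sqrt s/3}$ by Lemma~\ref{lem:time}(ii).
\end{proof}

\subsection{Higher moments of the gradient}

The point of the next estimate is that the exponent on the right exceeds $1$.

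\begin{proposition}\label{prop:improved}
For $0\le f\le1$, $t\ge2$ and $x\sim y$,
\[
(\nabla_{xy}P_tf)^2\le\frac Ct\big(P_tf(x)+t^{-3/2}\big)^{55/54}.
\]
\end{proposition}

\begin{proof}
We may assume that $t$ is large. Put $u_\tau=P_\tau(f+t^{-3/2})$, so that $t^{-3/2}\le u_\tau\le2$. For $\tau\in[t/2,t]$, H\"older's inequality and Lemma~\ref{lem:time}(i) give
\[
|\Delta u_\tau|\le Ct^{-1/2}u_\tau^{3/4}\le Cu_\tau .
\]
So the values of $u_\tau$ at adjacent vertices are comparable. With \eqref{eq:edge} we obtain
\begin{align}\label{eq:R23}
R_2[u_\tau]\le\frac Ctu_\tau,\qquad R_3[u_\tau]\le\frac Ctu_\tau^2\qquad(t/2\le\tau\le t).
\end{align}
Set
\[
\eps=\max\{u_t(x),u_t(y)\},\qquad\sigma=\frac{\sqrt\eps}4,\qquad m_p(s)=P_s(u_{t-s}^p)(x).
\]
Then $t^{1/4}/4\le\sigma t\le t/2$ and $\eps\le C\sigma$. By \eqref{eq:interpol} and \eqref{eq:R23}, we have $m_2'\le C\eps/t$ and $m_3'\le Cm_2/t$ on $[0,t/2]$. Therefore
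\begin{align}\label{eq:m3}
m_3(\sigma t)\le C\eps\sigma^2 .
\end{align}

Next consider $b(s)=m_{3/2}(s)-\eps^{3/2}$, for which $b'(s)=\la h_s,R_{3/2}[u_{t-s}]\ra\ge0$. We apply Lemma~\ref{lem:poincare} to $g=u_{t-s}^{3/4}$. Jensen's inequality gives $P_sg(x)\le\eps^{3/4}$. So, by Lemma~\ref{lem:compare}(ii),
\[
b(s)\le\Big(\frac53s+C\sqrt s\Big)b'(s)+Ce^{-\sqrt s/3}\le\frac95s\,b'(s)+Ce^{-\sqrt s/3}
\]
for $\sigma t\le s\le t$. Thus $(s^{-5/9}b)'\ge-Ce^{-\sqrt s/3}$ on this interval. We integrate and use $b(t)\le2\eps$. The error term decays faster than any power of $t$, and $\eps^{3/2}=4\eps\sigma$. This gives
\begin{align}\label{eq:m32}
m_{3/2}(\sigma t)\le C\eps\sigma^{5/9}.
\end{align}
By H\"older's inequality, \eqref{eq:m3} and \eqref{eq:m32},
\[
m_2(\sigma t)\le m_{3/2}(\sigma t)^{2/3}\,m_3(\sigma t)^{1/3}\le C\eps\sigma^{28/27}.
\]
The same bound holds with $y$ as the base point. Applying \eqref{eq:edge} at time $\sigma t$ to $u_{t-\sigma t}$, we find
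\[
(\nabla_{xy}u_t)^2\le\frac Ct\eps\sigma^{1/27}\le\frac Ct\eps^{55/54}.
\]
Finally, $\eps\le Cu_t(x)$.
\end{proof}

\begin{corollary}\label{cor:moments}
For $t\ge2$ and $y\sim x$ we have $\bE|r_y-1|^3+\bE|r_y-1|^4\le Ct^{-54/53}$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:improved} to the indicator functions of $\{r_y>1+a\}$ and $\{r_y<1-a\}$. If $\eps$ is the $\bP$-measure of one of these sets, we get $a^2\eps^2\le Ct^{-1}(\eps+t^{-3/2})^{55/54}$. Hence
\[
\bP(|r_y-1|>a)\le C(ta^2)^{-54/53}+2t^{-3/2}.
\]
Integration in $a$ bounds the contribution of $\{r_y\le2\lambda M^2\}$. On the complement, $r_y\le2M^2\ell$ by \eqref{eq:ell}, and we use $\bE\ell^4\le Ct^{-2}$.
\end{proof}

\section{Almost harmonic maps}\label{sec:maps}

In this section we derive the dimension bound from the infinitesimal form of \eqref{eq:E}. Let $\psi$ be bounded, and let $\sigma>0$ be summable with Lipschitz logarithm. Then $P_t\sigma/\sigma=1+t\Delta\sigma/\sigma+O(t^2)$ uniformly on $V$, so we may differentiate \eqref{eq:E} at $t=0$. By \eqref{eq:dtheta}, the result is
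\begin{align}\label{eq:bochner}
\la\Delta\sigma,W_\sigma\ra\ge2\sum_{xy\in E}w_{xy}\,\theta\big(\sigma(x),\sigma(y)\big)\nabla_{xy}\psi\,\nabla_{xy}\Delta\psi,
\end{align}
where
\[
W_\sigma(x)=\sum_{y\sim x}q(x,y)\,\omega(\nabla_{xy}\log\sigma)\,(\nabla_{xy}\psi)^2 .
\]

\subsection{Second and third moments}

Let $0<\eta\le1$. We call $\rho:V\to(0,\infty)$ \emph{$\eta$-flat} if $\la\rho,1\ra=1$ and $|\nabla_{xy}\log\rho|\le\eta$ on all edges. For a map $X:V\to\ell^2(V)$ we define
\[
\sS(x)=\frac12\sum_{y\sim x}q(x,y)(\nabla_{xy}X)^{\otimes2},\qquad
\sT(x)=\sum_{y\sim x}q(x,y)(\nabla_{xy}X)^{\otimes3}.
\]
Here $\ell^2(V)$ carries the unweighted scalar product $\xi\cdot\xi'$. Tensors carry the Hilbert-Schmidt norm $\|\cdot\|$, and the operator norm is denoted by $\|\cdot\|_{\rm op}$.

\begin{proposition}\label{prop:rigid}
Let $\rho$ be $\eta$-flat, and let $X$ be bounded with $\|\nabla_{xy}X\|\le L$ on all edges and $\|\Delta X\|\le L\eta$. Then
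\[
\sum_x\mu(x)\rho(x)\Big(\|\sT(x)\|^2+\sum_{y\sim x}\|\nabla_{xy}\sS\|^2\Big)\le C\eta^{1/48},
\]
where $C$ may also depend on $L$.
\end{proposition}

\begin{proof}
We may assume $\eta\le1/16$. By projection and monotone convergence, we may also assume that $X$ takes values in a finite-dimensional space. Let $\xi$ be a standard Gaussian vector in that space and put
\[
\psi=X\cdot\xi,\qquad S=\Gamma(\psi),\qquad T(x)=\sum_{y\sim x}q(x,y)(\nabla_{xy}\psi)^3 .
\]
For a random function $Y$ we write $[Y]=\mathbb E\la\rho,Y\ra$. We write $Y=O(\eps)$ if $\mathbb E|Y|^p\le C_p\eps^p$ at every vertex, or edge, for every $p\ge1$. With constants independent of the dimension, $\nabla\psi$, $S$ and $T$ are $O(1)$, and $\Delta\psi=O(\eta)$. For $Y,Z=O(1)$, summation by parts and the flatness of $\rho$ give
\begin{align}\label{eq:parts}
[Y\Delta Z]=-[\Gamma(Y,Z)]+O(\eta)=[Z\Delta Y]+O(\eta).
\end{align}
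Let $F$ be a random function with values in $[\frac12,4]$. Then $\Delta(\rho F)=\rho\,(\Delta F+O(\eta))$ and $W_{\rho F}=W_F+O(\eta)$. Using \eqref{eq:bochner} with $\sigma=\rho F$ and taking expectations, we obtain
\begin{align}\label{eq:test}
[W_F\,\Delta F]\ge-C\eta .
\end{align}

\textbf{Step 1: The quadratic term of $\Upsilon$.} Take $F=1+\sqrt\eta\,g$ with $g=-\sign\Delta S$. Then $W_F=S+O(\sqrt\eta)$, and \eqref{eq:test} and \eqref{eq:parts} give
\begin{align}\label{eq:DS}
\big[|\Delta S|\big]\le C\eta^{1/2}.
\end{align}

\textbf{Step 2: The cubic term of $\Upsilon$.} Let $\kappa=\eta^{1/6}$, $\delta=\eta^{1/4}$ and $\vartheta\in\{0,\pi/2\}$. Put
\[
\phi=\frac{\cos(\kappa\psi+\vartheta)}{2+\sin(\kappa\psi+\vartheta)},\qquad
g=-\sign(\phi\,\Delta T),\qquad
F=2+\sin(\kappa\psi+\vartheta)+\delta g .
\]
Since $\eta\le\kappa^2\le\delta\le\kappa$, Taylor's formula yields
\[
\Delta F=\delta\Delta g+O(\kappa^2),\qquad\nabla_{xy}\log F=\kappa\,\phi(x)\nabla_{xy}\psi+O(\delta).
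\]
The increments of $\log F$ are bounded. So the expansion of $\omega$ gives
\[
W_F=S+\frac\kappa6\phi T+O(\delta).
\]
By \eqref{eq:parts} and \eqref{eq:DS}, we have $|[S\Delta F]|\le C\eta^{1/2}$. As $\kappa^3=\delta^2=\eta^{1/2}$, inequality \eqref{eq:test} becomes
\[
\kappa\delta\,[\phi T\,\Delta g]\ge-C\eta^{1/2}.
\]
Now $\kappa\delta=\eta^{5/12}$ and $\Delta(\phi T)=\phi\Delta T+O(\kappa)$. By \eqref{eq:parts} and the choice of $g$, it follows that $[|\phi\Delta T|]\le C\eta^{1/12}$. The values of $|\phi|$ for the two choices of $\vartheta$ add up to at least $1/3$. Hence
\begin{align}\label{eq:DT}
\big[|\Delta T|\big]\le C\eta^{1/12}.
\end{align}

\textbf{Step 3: Conclusion.} Let $Y\in\{S,T\}$. From \eqref{eq:parts}, \eqref{eq:DS} and \eqref{eq:DT} we get
\[
[\Gamma(Y)]\le\big[Y^2|\Delta Y|\big]^{1/2}\big[|\Delta Y|\big]^{1/2}+C\eta\le C\eta^{1/24}.
\]
Since $(\nabla_{xy}\psi)^3$ is antisymmetric in $x$ and $y$,
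\[
\la\rho,T^2\ra=-\sum_{xy\in E}w_{xy}(\nabla_{xy}\psi)^3\,\nabla_{xy}(\rho T).
\]
Therefore $[T^2]\le C[\Gamma(T)]^{1/2}+C\eta\le C\eta^{1/48}$.

Finally, $S=\sS(\xi,\xi)$ and $T=\sT(\xi,\xi,\xi)$. A symmetric $j$-tensor $\mathsf A$ satisfies $\mathbb E\,\mathsf A(\xi,\dots,\xi)^2\ge j!\,\|\mathsf A\|^2$, as one sees by projecting onto the Hermite polynomials of degree $j$. We apply this to $\nabla_{xy}\sS$ and to $\sT(x)$.
\end{proof}

\subsection{The dimension bound}

\begin{lemma}\label{lem:design}
For every map $X:V\to\ell^2(V)$ and every $x\in V$,
\[
\tr\sS(x)\le n\,\|\sS(x)\|_{\rm op}+C\|\sT(x)\|^{2/3}.
\]
\end{lemma}

\begin{proof}
Let $m=\deg(x)$. As $\sS(x)$ has rank at most $m$, we may assume $m\ge n+1$. We equip the functions on the neighbors of $x$ with the scalar product $\sum_yq_ya_yb_y$, where $q_y=q(x,y)$.

Suppose that the trilinear form $\sum_yq_ya_yb_yc_y$ vanishes on a subspace $U$. Choose $a\in U$ that is nonzero at every $y$ at which some element of $U$ is nonzero. Then $aU$ has the same dimension as $U$ and is orthogonal to $U$. Thus $2\dim U\le m\le D$. So the form does not vanish on any subspace of dimension $n+1$. The Grassmannian is compact and $q_y\in[M^{-2},M^2]$. Hence the norm of the form on every such subspace is at least $c>0$.

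Let $\sigma_1\ge\sigma_2\ge\dots$ be the singular values of the map $\xi\mapsto(\nabla_{xy}X\cdot\xi)_{y\sim x}$. The numbers $\sigma_j^2/2$ are the eigenvalues of $\sS(x)$. If $\sigma_{n+1}>0$, the range of the map contains a subspace of dimension $n+1$ whose unit vectors have preimages of norm at most $1/\sigma_{n+1}$. Therefore $c\,\sigma_{n+1}^3\le\|\sT(x)\|$. This bounds all eigenvalues except the first $n$.
\end{proof}

\section{The averaged Li-Yau inequality}\label{sec:LY}

For $t\ge2$ we apply the previous section to the bounded map
\[
X(x)=X_t(x)=\sqrt{8t\,p_t(x,\cdot)}\in\ell^2(V).
\]

\begin{lemma}\label{lem:X}
There is $\gamma_0>0$ such that the following holds for $t\ge2$.
\begin{itemize}
\item[(i)] $\|\nabla_{xy}X\|\le C$ on all edges, and $\|\Delta X\|\le Ct^{-\gamma_0}$.
\item[(ii)] $|2tI_t-\tr\sS|\le Ct^{-\gamma_0}$.
\item[(iii)] For every $o\in V$ and every integer $R\ge1$,
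\[
\|\sS(o)\|_{\rm op}\le1+CR^{-1/2}+CR^Ct^{-\gamma_0}+\sum_{xy\subset B(o,R)}\|\nabla_{xy}\sS\|,
\]
where the sum runs over the edges inside the ball.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We have $\|\nabla_{xy}X\|^2=8t\,\bE(\sqrt{r_y}-1)^2$. Since $(\sqrt r-1)^2\le r\log r-r+1$, this is bounded by Proposition~\ref{prop:harnack}. Next, $2(\sqrt r-1)=(r-1)-(\sqrt r-1)^2$. Together with \eqref{eq:ell} this gives
\[
\|\Delta X(x)\|^2\le Ct\Big(\bE\ell^2+\sum_{y\sim x}\bE|r_y-1|^4\Big)\le Ct^{-1/53},
\]
by Lemma~\ref{lem:time}(i) and Corollary~\ref{cor:moments}.

(ii) We have $I_t(x)=\sum_{y\sim x}q(x,y)\bE[r_y\log r_y-r_y+1]$, and
\[
\big|r\log r-r+1-2(\sqrt r-1)^2\big|\le C|r-1|^3\qquad(r\ge0).
\]
So the claim follows from Corollary~\ref{cor:moments}.

(iii) Choose $r$ as in \eqref{eq:folner} with center $o$. Put $B=B(o,r+1)$ and let $\nu=\nu_B$ be as in \eqref{eq:nu}. Let $\xi$ be a finitely supported unit vector, $\psi=X\cdot\xi$ and $f=\xi/\sqrt\nu$. By \eqref{eq:reverse} with $\rho=1_B$,
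\begin{align}\label{eq:ballenergy}
\sum_{xy\subset B}w_{xy}\big(\sqrt{2t}\,\nabla_{xy}P_tf\big)^2\le\mu(B).
\end{align}
For an edge $xy$ inside $B$ we have
\[
\sqrt{2t}\,\nabla_{xy}P_tf=\sum_z\xi(z)\,(\nabla_{xy}X)(z)\,\frac{\sqrt{p_t(x,z)}+\sqrt{p_t(y,z)}}{2\sqrt{\nu(z)}}.
\]
Put $\beta(z)=\sum_{x'y'\subset B}|\nabla_{x'y'}\sqrt{p_t(\cdot,z)}|$. The ball $B$ is connected and $\nu(z)$ is an average of $p_t(\cdot,z)$ over $B$. Hence the last fraction differs from $1$ by at most $\beta(z)/\sqrt{\nu(z)}$. Moreover, $p_t(x',\cdot)\le M^2|B|\nu$ for $x'\in B$. By Corollary~\ref{cor:moments},
\[
\big(\sqrt{2t}\,\nabla_{xy}P_tf-\nabla_{xy}\psi\big)^2\le8t\sum_z\frac{\beta(z)^4}{\nu(z)}\le C|B|^5t^{-1/53}.
\]
We insert this into \eqref{eq:ballenergy} and use (i) and \eqref{eq:poly}. The result is
\[
\sum_{x\in B(o,r)}\mu(x)\,\sS(x)(\xi,\xi)\le\sum_{xy\subset B}w_{xy}(\nabla_{xy}\psi)^2\le\mu(B)\big(1+CR^Ct^{-1/106}\big).
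\]
Divide by $\mu(B(o,r))$, apply \eqref{eq:folner}, and compare $\sS(x)$ with $\sS(o)$ along a shortest path. This proves (iii), and $\gamma_0=1/106$ works throughout.
\end{proof}

\begin{proposition}\label{prop:flat}
If $\rho$ is $\eta$-flat and $t\ge2$, then
\[
\la\rho,\|\sS\|_{\rm op}\ra\le1+C(\eta^\gamma+t^{-\gamma}),\qquad
2t\la\rho,I_t\ra\le n+C(\eta^\gamma+t^{-\gamma}).
\]
\end{proposition}

\begin{proof}
After enlarging $\eta$, we may assume $t^{-\gamma_0}\le\eta$. Then Proposition~\ref{prop:rigid} applies to $X$. If $R\le1/\eta$, the values of $\rho$ on a ball of radius $R$ are comparable. We sum Lemma~\ref{lem:X}(iii) against $\mu\rho$ and use \eqref{eq:poly} and the Cauchy-Schwarz inequality. This gives
\[
\la\rho,\|\sS\|_{\rm op}\ra\le1+CR^{-1/2}+CR^C\eta^{1/96}.
\]
The first claim follows if $R$ is the integer part of a sufficiently small power of $1/\eta$. By Lemma~\ref{lem:X}(ii), Lemma~\ref{lem:design} and Proposition~\ref{prop:rigid},
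\[
2t\la\rho,I_t\ra\le n\la\rho,\|\sS\|_{\rm op}\ra+C\la\rho,\|\sT\|^2\ra^{1/3}+C\eta\le n+C\eta^\gamma.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:LY}]
By \eqref{eq:Icrude} we may assume $t\ge4$. Fix $x$ and $s\ge\sqrt t$. For $\eta\in(0,1]$ define
\[
\rho(y)=\sup_{z\in V}e^{-\eta d(y,z)}h_s(z).
\]
Then $\rho\ge h_s$, and $\log\rho$ is $\eta$-Lipschitz. Following shortest paths from $y$, we see that
\[
\rho(y)-h_s(y)\le\sum_{zz'\in E}e^{-\eta d(y,\{z,z'\})}\,|\nabla_{zz'}h_s|.
\]
We sum over $y$ and use \eqref{eq:poly}, \eqref{eq:L1grad} and Lemma~\ref{lem:time}(iii). This yields
\[
\la\rho,1\ra\le1+C\eta^{-C}t^{-1/8}.
\]
Let $\eta=t^{-c}$ with $c$ so small that the right-hand side is at most $1+Ct^{-1/16}$. Proposition~\ref{prop:flat}, applied to $\rho/\la\rho,1\ra$, gives
\[
P_sI_t(x)=\la h_s,I_t\ra\le\la\rho,I_t\ra\le\frac n{2t}+\frac C{t^{1+\gamma}}.
\]
This is \eqref{eq:LY}. For $T\ge4$ we estimate the integral in \eqref{eq:HI} by \eqref{eq:LY} on $[1,T-\sqrt T]$ and by \eqref{eq:Icrude} on $[T-\sqrt T,T]$. We obtain
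\[
H_T\le C+\int_1^T\varphi(t)\,dt\le\frac n2\log T+C .
\]
For $1\le T\le4$, the bounds \eqref{eq:HI} and \eqref{eq:Icrude} suffice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:volume}]
By \eqref{eq:BH} and \eqref{eq:entropy}, $\log|B(x,r)|\le n\log r+C$.
\end{proof}

\section{Finite graphs and Cayley graphs}\label{sec:cor}

For abelian Cayley graphs, a bound of the kind stated in Corollary~\ref{cor:gap} goes back to Friedman, Murty and Tillich \cite{FMT06}. We show that some ball of radius $C\lambda_1^{-1/2}$ carries half of the volume.

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Let $\pi=\mu/\mu(V)$. We have $J_t=\partial_t(H_t+P_t\log\mu)$ and $\partial_tH_t=\Delta H_t+I_t$. Hence $\pi(J_t)=\pi(I_t)\le C/t$ for all $t>0$. By \eqref{eq:L1grad}, $\frac d{dt}\la h_t,d(x,\cdot)\ra\le CJ_t(x)^{1/2}$, and so
\[
\sum_{x,z}\pi(x)p_t(x,z)\,d(x,z)\le C\sqrt t .
\]
Next we apply the spectral gap inequality to $\sqrt{h_t}$. Since $4(\sqrt b-\sqrt a)^2\le(b-a)(\log b-\log a)$, it gives
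\[
\|p_t(x,\cdot)-\pi\|_{\rm TV}^2\le1-\Big(\sum_z\sqrt{p_t(x,z)\pi(z)}\Big)^2\le\frac{J_t(x)}{4\lambda_1}.
\]
The two estimates imply
\[
\sum_x\pi(x)\,\pi\big(B(x,r)\big)\ge1-\frac{C\sqrt t}r-\frac C{\sqrt{\lambda_1t}}.
\]
Take $t=C_1/\lambda_1$ and $r=C_2\lambda_1^{-1/2}$, with $C_1$ and then $C_2$ large. The right-hand side is at least $1/2$, and $r\ge1$ because $\lambda_1\le C$. Theorem~\ref{theo:volume} now gives $|V|\le C\lambda_1^{-n/2}$.
\end{proof}

\begin{remark}
A lower curvature bound $-K<0$ means that \eqref{eq:E} holds with an extra factor $e^{2Kt}$ on the right. In that case the proofs of Proposition~\ref{prop:harnack} and Corollary~\ref{cor:crude} are unchanged for $t\le1/K$ and $r^2\le1/K$. The argument above, with \eqref{eq:poly} in place of Theorem~\ref{theo:volume}, then shows that $|V|\le C\lambda_1^{-C}$ if $K\le c\lambda_1$. So the entropic curvature of large expanders is bounded above by a negative constant.
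\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
By \eqref{eq:poly} and Gromov's theorem \cite{Gro81}, the group has a torsion-free nilpotent subgroup $\mathcal N$ of finite index. Let $k$ be the rank of its abelianization. We use two known facts. First, the harmonic functions of at most linear growth on $G$ form a space of dimension $k+1$, see \cite{MPTY17}. Second, by Bass's formula \cite{Bas72}, the degree of growth of $\mathcal N$ exceeds $k$ unless $\mathcal N$ is abelian.

Write $\sS_t$ for the operator $\sS$ associated with $X_t$. By transitivity, $I_t(x)$ and the eigenvalues of $\sS_t(x)$ do not depend on $x$. Normalizing $e^{-\eta d(o,\cdot)}$ gives an $\eta$-flat function for every $\eta$. So Proposition~\ref{prop:flat} shows that $\|\sS_t(o)\|_{\rm op}\le1+Ct^{-\gamma}$.

We claim that the $(k+1)$st eigenvalue of $\sS_t(o)$ tends to $0$. Otherwise, along a sequence $t\to\infty$, there are orthonormal eigenvectors $\xi_1,\dots,\xi_{k+1}$ whose eigenvalues stay away from $0$. By Lemma~\ref{lem:X}(i), along a subsequence the functions $(X_t-X_t(o))\cdot\xi_i$ converge pointwise to Lipschitz harmonic functions $\psi_i$. The matrix $\big(\Gamma(\psi_i,\psi_j)(o)\big)$ is diagonal and positive definite. So $1,\psi_1,\dots,\psi_{k+1}$ are linearly independent, which contradicts the first fact.

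Since $\sS_t(o)$ has rank at most $D$, Lemma~\ref{lem:X}(ii) now gives $\limsup_{t\to\infty}2tI_t\le k$. By \eqref{eq:HI} and \eqref{eq:BH}, the degree of growth is at most $k$. Hence $\mathcal N\cong\Z^k$, and $k\le n$ by Theorem~\ref{theo:volume}.
\end{proof}

\end{document}
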